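# Ergodicity and Unbounded Orbits for Lagrangian Systems on Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study typical orbits of a particle moving on a closed hyperbolic manifold in a smooth time-periodic potential. Theorem A says that, for almost every potential, the orbits with bounded energy form a set of finite Liouville measure. Theorem B says that, on a surface, almost every potential has one ergodic component that fills the entire phase space up to a set of finite measure. Almost every orbit in this component reaches arbitrarily high energies and comes back infinitely often. Thus unbounded orbits are the rule in Mather's acceleration problem, and on surfaces the ergodic hypothesis holds outside a finite volume. By KAM theory that exception cannot be removed.

## Section 0: Introduction.

Variational methods produce orbits, but they seldom say how much of the phase space those orbits represent. Boyland and Golé [BG] showed that time-periodic Lagrangian systems on a closed hyperbolic manifold $M$ contain, at arbitrarily high speeds, compact invariant sets semiconjugate to the geodesic flow. In this topological sense the dynamics of the geodesic flow persists. The geodesic flow is also ergodic, and one would like to know whether this persists as well. We consider the question for the mechanical Lagrangians
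$$L(x,v,t)=\tfrac12\|v\|^2-V(x,t),\qquad V\in C^\infty(M\times S^1).$$

Energy is not conserved in these systems. Mather [Ma] discovered that a generic periodic forcing of a geodesic flow can drive it to infinity. His theorem has been reproved and extended in [BT], [DLS], [GT] and [GL]. These proofs select special orbits by shadowing, and give no lower bound on their Liouville measure. The general problem of measuring the sets of bounded, escaping and oscillatory orbits is surveyed in [D].

The energy of a fast orbit should resemble a random walk. Diffusion limits are known in related systems, on finite intervals of rescaled time ([DL], [GKMR]). They do not decide whether a typical orbit is bounded. In low dimensions the walk should be recurrent; in the random model of [SD], transience is obtained above dimension five. A typical orbit then keeps returning to low speeds, where there may be elliptic islands and no hyperbolicity is available. One passage through this region can undo all the expansion gained before it. Islands that reach arbitrarily high energies do occur in related models [DS].

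Our results hold for *almost every* $V$ in the sense of prevalence [HSY]. This means that there is a compactly supported probability measure on $C^\infty(M\times S^1)$ such that, for every $V_0$, the conclusion holds for $V_0+W$ for almost every $W$. In particular it holds for a $C^\infty$-dense set of potentials. Let $f:TM\to TM$ be the time-one map of the Euler-Lagrange flow, and let $m$ be the Liouville measure. It is $f$-invariant and infinite.

**Theorem A:** *Let $M$ be a closed hyperbolic manifold. For almost every $V$ there is an $f$-invariant set $S\subset TM$ such that every forward orbit in $S$ has unbounded speed, and*
$$m\big(\{\|v\|\ge R\}\setminus S\big)\le \exp\big(-\tfrac13(\log R)^2\big)$$
*for all large $R$. In particular, the union of all bounded orbits has finite measure.*

The proof compares the deterministic system with a noisy one. Suppose that $V$ has a random component at a very fine scale. As long as an orbit does not come close to its own past, it meets that component as if it were fresh noise. We show that close returns at high speed are improbable for a very long time, whatever happens at low speed (Lemma 2.3). True orbits then have nearly the same distribution as the paths of a Markov chain that preserves $m$ (Proposition 2.1). Hyperbolicity amplifies the tiny noise and gives a Poincaré inequality for the chain (Proposition 3.1). The low-speed region enters only through the fact that it preserves volume.

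The same two propositions determine the invariant subsets of $S$ when $M$ is a surface.

**Theorem B:** *Let $M$ be a closed hyperbolic surface. For almost every $V$, the set $S$ in Theorem A can be chosen so that $f|_S$ is conservative and ergodic. Thus almost every orbit in $S$ visits each subset of $S$ of positive measure infinitely often, and is oscillatory:*
$$\liminf_{t\to\infty}\|v(t)\|<\infty,\qquad \limsup_{t\to\infty}\|v(t)\|=\infty .$$

Neither theorem holds for all $V$, since a time-independent potential conserves energy. Nor can $S$ have full measure in general. For an open set of potentials $f$ has an elliptic fixed point with nondegenerate twist, and hence invariant tori of positive total measure. For almost every potential in that open set, Theorem B gives the coexistence of KAM tori with an ergodic component of infinite measure. We know of no earlier proof that the unbounded orbits have positive measure for any smooth potential on a hyperbolic surface.

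Several ideas come from elsewhere. Treating a frozen random field as noise until the path meets itself goes back to Kesten and Papanicolaou [KP]. Blumenthal, Xue and Young [BXY] showed that exponentially small noise suffices in strongly hyperbolic maps; see [DFO] for random maps that are repeated periodically. Reducing a close return to one of shorter period is in the spirit of Kaloshin and Hunt [KH]. Section 3 is a quantitative form of Hopf's argument combined with accessibility (*cf.* [PS]). Two closed orbits with different averages are also the source of energy growth in [GT].

## Section 1: Preliminaries.

### §1.1 Mechanical systems.

Throughout, $M$ is closed and connected, with curvature $-1$ and dimension $n\ge2$, and $S^1=\mathbb R/\mathbb Z$. The equation of motion is $\nabla_t\dot x=-\nabla V$. Its evolution from time $s$ to time $t$ is $\Phi_{s,t}:TM\to TM$, so $f=\Phi_{0,1}$. For $z=(x,v)$ we write $\|z\|=\|v\|$, and we put
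$$\mathcal T[a,b]=\{z: a\le\|z\|\le b\}.$$
The energy $E=\frac12\|v\|^2+V$ satisfies $\dot E=\partial_tV$. Hence energy and speed change by a bounded amount in one period.

Embed $M$ isometrically in a Euclidean space. This embeds $TM$ as well. Let $d$ be the resulting Euclidean distance on $TM$, and let $B(z,\eta)$ denote its balls. For $R$ large, $\|z\|\le 6R$ and $\eta\le1$,
$$R^{-C}\eta^{2n}\le m(B(z,\eta))\le R^C\eta^{2n}.\tag{1.1}$$

We fix a potential $V_0$ that satisfies the following.

**Standing Hypothesis 1.0:** *There are closed geodesics $\Gamma_1,\Gamma_2$ on which the averages $\bar u_1,\bar u_2$ of $u=\partial_tV_0(\cdot,0)$ are different.*

The letter $C$ denotes constants that depend only on $M$ and $V_0$, unless something else is said. Its value may change from line to line.

### §1.2 Random potentials.

Choose a smooth function $\chi$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Choose $b_1,b_2\in C_c^\infty(0,1)$ with
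$$\int(1-\sigma)b_1\,d\sigma=\int b_2\,d\sigma=1,\qquad \int b_1\,d\sigma=\int(1-\sigma)b_2\,d\sigma=0.\tag{1.2}$$
For each sufficiently small $\rho=2^{-k}$, divide $[0,1]$ into *slots* $I=[\theta,\theta+\rho^2]$, and choose a maximal $\rho$-separated set in $M$, called the *net*. A *cell of scale $\rho$* is the product of a slot and the closed $3\rho$-ball about a net point.

Let $y$ be normal coordinates at that net point. To the cell and a *coefficient* $c=(c_1,c_2)\in[-1,1]^{2n}$ we attach the function
$$\alpha(\rho)\,\chi(|y|/\rho)\sum_{l=1,2}\langle c_l,y\rangle\, b_l\Big(\frac{t-\theta}{\rho^2}\Big),\qquad \alpha(\rho)=e^{-(\log\rho)^2}.$$
Let $\omega\in\Omega$ be a choice of coefficients for all cells of all scales. Let $\mathbf P$ make the coefficients independent and uniformly distributed, and let $W_\omega$ be the sum of the attached functions.

Cells of one scale have bounded overlap, so scale $\rho$ contributes at most $C_j\alpha(\rho)\rho^{-2j}$ to the $C^j$ norm. Thus the $W_\omega$ lie in a compact subset of $C^\infty$. Also $\partial_tW_\omega(\cdot,0)=0$, so $V_0+W_\omega$ has the same function $u$ as $V_0$.

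From now on $V=V_0+W_\omega$. All constants will be uniform in $\omega$, and we prove the theorems for $\mathbf P$-almost every $\omega$.

This suffices. Fix $V_*$ satisfying Hypothesis 1.0. For any potential $V_1$, the potential $V_1+sV_*$ satisfies the hypothesis for all but at most one $s$. So the distribution of $sV_*+W_\omega$, with $s$ uniform in $[0,1]$, is the measure required for prevalence.

### §1.3 Hyperbolicity at high speed.

Let $F$ be a component of the bundle of orthonormal frames $(e_0,\dots,e_{n-1})$ of $M$. It is a compact quotient of $G=SO_0(n,1)$, and $G$ acts on it from the right. Let $\mu$ be its Haar measure.

The left-invariant vector fields on $F$ have a basis consisting of the geodesic field $X$, the horocyclic fields $U_i^\pm$ for $1\le i<n$, and the rotations fixing $e_0$. The time-$t$ map of $X$ multiplies $U_i^\pm$ by $e^{\pm t}$ and fixes the other basis fields. The field $U_i^\pm$ moves the base point with velocity $e_i$. The $U_i^\pm$ generate the Lie algebra of $G$.

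We lift the motion at high speed to $F\times\mathbb R$, with $E$ as the second coordinate. The velocity is $v=re_0$, where $r=\sqrt{2(E-V)}$, and the frame moves by
$$\nabla_te_0=-r^{-1}\sum_{i\ge1} dV(e_i)e_i,\qquad \nabla_te_i=r^{-1}dV(e_i)e_0 .$$
The lift preserves $r^{n-2}d\mu\,dE$. With $\mu$ suitably normalized, this measure projects to $m$. We use the same symbols for maps, functions and sets and for their lifts.

A *slab of speed $r_0$* is a set on which $|E-\frac12r_0^2|$ is bounded by a fixed constant. On a slab, $r-r_0$ is $O(1/r_0)$ together with its derivatives. So the lifted vector field has the form
$$r_0X+Y_t,\qquad \|Y_t\|_{C^2}\le C,\qquad dE(Y_t)=\partial_tV.\tag{1.3}$$

**Lemma 1.1:** *Let $s<t\le s+2$ and let $r_0$ be large. On a slab of speed $r_0$ at time $t$ there are vector fields $\hat U_i^+$, depending smoothly on $t$, with the following properties.*

*(a) $\hat U_i^+-U_i^+$ is $O(1/r_0)$ in $C^0$ and $O(1)$ in $C^1$, and $\partial_t\hat U_i^+=O(r_0)$.*

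*(b) $\|D\Phi_{t,\sigma}\hat U^+_i\|\le Ce^{-r_0|t-\sigma|}$ for $\sigma$ between $s$ and $t$.*

*(c) If $n=2$, then $\operatorname{div}\hat U_1^+=O(1/r_0)$.*

*For $t<s\le t+2$ there are fields $\hat U_i^-$, close to $U_i^-$, with the same properties.*

**Proof:** Use the basis above together with $\partial_E$. Write a tangent vector as $\xi=(\xi^+,\xi^c)$, where $\xi^+$ collects the components along the $U_i^+$ and $\xi^c$ collects all the others. By (1.3) the linearized equation is
$$\dot\xi=r_0\Lambda\xi+B\xi .$$
Here $B$ is bounded in $C^1$. The matrix $\Lambda$ is diagonal, with entries $1$ on $\xi^+$ and entries $0$ or $-1$ on $\xi^c$.

Push the plane field $\{\xi^c=0\}$ forward from time $s$. Its image is the graph $\xi^c=\zeta\xi^+$, where $\zeta(s)=0$ and, along orbits,
$$\dot\zeta=r_0(\Lambda_c-1)\zeta+B_{c+}+B_{cc}\zeta-\zeta B_{++}-\zeta B_{+c}\zeta .\tag{1.4}$$
The entries of $\Lambda_c-1$ are at most $-1$, so $\|\zeta\|\le C/r_0$. Put $\hat U_i^+=U_i^++\zeta U_i^+$. On the graph, $\log|\xi^+|$ grows at the rate $r_0+O(1)$. This gives (b).

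A unit vector at time $t$ comes from a vector of length at most $Ce^{r_0(t-\sigma)}$ at time $\sigma$. Differentiating (1.4) in the direction of such a vector gives
$$\|D\zeta\|\le C\int_s^te^{-r_0(t-\sigma)}e^{r_0(t-\sigma)}\,d\sigma\le C .$$
Together with (1.3) and (1.4), this gives $\partial_t\zeta=O(r_0)$, and (a) follows.

If $n=2$, the invariant measure is $d\mu\,dE$, and $U_1^+$ preserves it. So the push-forward of $U^+_1$ is divergence free. This push-forward is $J\hat U_1^+$, where
$$\log J=\int_s^t(r_0+B_{++}+B_{+c}\zeta)\,d\sigma .$$
By (b) and the bound on $D\zeta$, we have $\operatorname{div}\hat U_1^+=-\hat U_1^+\log J=O(1/r_0)$. The fields $\hat U_i^-$ are obtained by reversing time. ∎

## Section 2: Orbits and pseudo-orbits.

### §2.1 The noisy system.

Let $R$ be large, and put
$$\tau=\lfloor e^{(\log R)^3}\rfloor,\qquad \delta=\tau^{-20},\qquad \varepsilon(\eta)=e^{-|\log\eta|^3},\qquad \varepsilon=\varepsilon(\delta).$$
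We use three nested zones:
$$Z_0=\mathcal T[R^{1/3},3R],\qquad Z_1=\mathcal T[R^{1/4},4R],\qquad Z_2=\mathcal T[R^{1/5},5R].$$

A *random kick* acts as follows. A point $z\in Z_1$ jumps to a point of $Z_1\cap B(z,\varepsilon)$ with the constant density
$$k_R=\Big(2\sup_{z'\in Z_1}m(B(z',\varepsilon))\Big)^{-1}$$
with respect to $m$. With the remaining probability it stays where it is. Points outside $Z_1$ do not move. The kick does not depend on $\omega$.

For fixed $\omega$, the *noisy system* is the Markov chain in which $z_{j+1}$ is obtained from $z_j$ by a random kick followed by $f$.

In this section the coefficients of all cells of scale larger than $\delta$ are fixed arbitrarily, and $\mathbf P$ refers to the remaining ones. The estimates do not depend on the values fixed.

**Proposition 2.1:** *Distribute $\omega$ according to $\mathbf P$ and $z_0$ according to $m$ restricted to $\mathcal T[0,R]$. Let $\nu$ be the resulting measure on true orbits $(z_0,\dots,z_\tau)$, and let $\nu'$ be the measure on paths of the noisy system. Then $|\nu(A)-\nu'(A)|\le\tau^{-6}$ for every Borel set $A$.*

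### §2.2 The main technical lemma.

The first step shows that a kick at an isolated point of an orbit can be absorbed into the potential.

**Lemma 2.2:** *Let $\eta\le\delta$, $0\le j<\ell\le\tau$ and $\|z_0\|\le5R$. Let $\kappa_0,\dots,\kappa_{\ell-1}$ be measurable maps of $TM$ that do not depend on $\omega$ and move points by at most $\varepsilon(\eta)$. Define $\mathbf z=(z_0,\dots,z_\ell)$ by $z_{i+1}=f\kappa_iz_i$. Define $\mathbf z'$ in the same way, with $\kappa_j$ replaced by the identity.*

*Let $A$ be a Borel set of sequences, each of which satisfies either $\kappa_jz_j=z_j$ or*
$$d(z_i,z_j)\ge\eta\quad\text{for all } i\ne j,\ 0\le i<\ell.\tag{2.1}$$
*Then $|\mathbf P(\mathbf z\in A)-\mathbf P(\mathbf z'\in A)|\le\eta^{1/2}$.*

**Proof:** The two sequences agree up to index $j$, and they agree entirely if $\kappa_jz_j=z_j$. So we may assume that (2.1) holds throughout $A$.

All speeds involved are at most $C\tau$, and all accelerations in the ambient Euclidean space are at most $C\tau^2$. Take the scale $\rho$ with $\eta^3/2<\rho\le\eta^3$. Put $\theta_0=\eta/(C_1\tau^2)$ with $C_1$ large, and consider only the slots of scale $\rho$ contained in $[0,\theta_0]$.

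Take either of the two sequences, and suppose it lies in $A$. For $i\neq j$, let $x_i(t)$, $0\le t\le1$, be the solution starting at $\kappa_iz_i$. Let $x_j(t)$ be the solution starting at $z_j$. For a slot $I=[\theta,\theta+\rho^2]$, the *chosen cell* is the cell over $I$ whose net point is nearest to $x_j(\theta)$, with ties broken by a fixed order. Call $I$ *free* if no $x_i$ with $i\ne j$ meets the chosen cell.

We first show that most slots are free. If $x_i$ meets the chosen cell, then $|x_i(\theta)-x_j(\theta)|\le C\rho$. By (2.1), either the initial positions or the initial velocities of $x_i$ and $x_j$ differ by at least $\eta/4$.

In the first case the two curves stay $\eta/8$ apart on $[0,\theta_0]$. In the second case, the component of $x_i-x_j$ along the initial difference of velocities increases at a rate of at least $\eta/8$. So each $i$ spoils only slots that begin in an interval of length $C\rho/\eta$. The proportion of slots that are not free is therefore at most
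$$C\tau\rho/(\eta\theta_0)\le C\tau^3\eta.\tag{2.2}$$

Now fix a slot $I$ and a cell over it. Condition on all coefficients except the coefficient $c$ of this cell. For each of the two sequences, consider the event that it lies in $A$, that this cell is the chosen one, and that $I$ is free.

Solutions do not depend on $c$ before they first meet the cell. Hence $x_0,\dots,x_{j-1}$ either miss the cell for every $c$, or miss it for no $c$. We need only consider the first case. Then $z_j$ and the choice of cell do not depend on $c$, and we may assume that our cell is chosen.

Let $w$ and $w'$ be the states at time $\theta$ of the solutions starting at $\kappa_jz_j$ and $z_j$. They do not depend on $c$ either, and $d(w,w')\le C\varepsilon(\eta)$. Let $\Psi(c,w)$ be the state at the end of the slot. In our event the later segments miss the cell, so they are determined by this state alone. Thus there is a set $D\subset TM$, independent of $c$, such that the two events are
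$$\{\Psi(c,w)\in D\}\qquad\text{and}\qquad\{\Psi(c,w')\in D\}.$$

During the slot both solutions stay in the region where $\chi=1$. In the variables $\sigma=(t-\theta)/\rho^2$, $q=y/\rho^2$ and $p=\dot y$, they satisfy
$$\frac{dq}{d\sigma}=p,\qquad \frac{dp}{d\sigma}=\rho^2H(q,p,\sigma)-\alpha(\rho)\rho^2\big(\mathrm{Id}+O(\rho^2)\big)\sum_lc_lb_l(\sigma).$$
Here $H$ does not depend on $c$, and its first two derivatives in $(q,p)$ are at most $C\tau^2$. By (1.2), in these variables,
$$\partial_c\Psi=-\alpha(\rho)\rho^2\big(\mathrm{Id}+O(\rho^2\tau^2)\big)\quad\text{on }[-2,2]^{2n}.$$
All first and second derivatives of $\Psi$ in $(c,w)$ are at most $\rho^{-C}$.

By the inverse function theorem, the equation $\Psi(\tilde c,w)=\Psi(c,w')$ defines an injective map $c\mapsto\tilde c$ on $[-1,1]^{2n}$. Its $C^1$ distance from the identity is at most $\alpha(\rho)^{-C}\varepsilon(\eta)\le\varepsilon(\eta)^{1/2}$. So the probabilities of the two events differ by at most $C\varepsilon(\eta)^{1/2}$.

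Sum over the at most $C\rho^{-n}$ cells over $I$, average over $I$, and use (2.2). The total error is at most
$$C\rho^{-n}\varepsilon(\eta)^{1/2}+C\tau^3\eta\le\eta^{1/2}.$$
∎

### §2.3 Near returns.

Given an orbit $z_i=f^iz_0$, call $(i,i')$ a *near return* if $0\le i<i'\le\tau$ and $d(z_i,z_{i'})\le2\delta$. Its *length* is $i'-i$.

**Lemma 2.3:** *The set of $(\omega,z_0)$ that have a near return $(i,i')$ with $z_i\in Z_1$ or $z_{i'}\in Z_1$ has $\mathbf P\times m$ measure at most $\tau^{-7}$.*

**Proof:** Put $\delta'=\varepsilon^2$ and $\varepsilon'=\varepsilon(\delta')$. Note that $|\log\varepsilon'|\le C(\log R)^{27}$. For $z_0\in Z_2$ and $1\le j\le\tau$, consider two events:
$$\mathcal A_j:\quad d(z_j,z_0)\le\delta',\ \text{ and }\ d(z_i,z_0)\ge\delta\ \text{ for }0<i<j;$$
$$\mathcal B_j:\quad d(z_j,z_0)\le2\delta,\ \text{ and }\ d(z_i,z_{j-1})\ge\delta'\ \text{ for }0\le i<j-1.$$
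Volume preservation will make the first event improbable, and hyperbolicity the second.

For $\mathcal A_j$, move $z_0$ to a point distributed uniformly in $B(z_0,\varepsilon)$. Since $f^j$ preserves $m$, the new orbit ends in $B(z_0,\delta')$ with probability at most $R^C(\delta'/\varepsilon)^{2n}$, by (1.1). Apply Lemma 2.2 with $\eta=\delta$ to each realization of this kick. We obtain
$$\mathbf P(\mathcal A_j)\le\delta^{1/2}+R^C\varepsilon^{2n}\le2\delta^{1/2}.$$

For $\mathcal B_j$, we first claim that if $z\in\mathcal T[R^{1/6},6R]$ and $B'$ is any ball of radius $2\delta$, then
$$m\big(f(B(z,\varepsilon'))\cap B'\big)\le R^C\delta\; m(B(z,\varepsilon')).\tag{2.3}$$
Let $D$ be the lift of the set on the left. Let $h_a$ be the flow of the field $\hat U_1^+$ given by Lemma 1.1 for $(s,t)=(0,1)$. For $0\le a\le a_0$, with $a_0$ a small constant, $h_a$ moves base points a distance at least $a/2$.

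Hence the sets $h_aD$ are pairwise disjoint when $a\in[0,a_0]$ runs over the multiples of $C\delta$. By Lemma 1.1(a), each has measure at least $m(D)/C$. By Lemma 1.1(b), each lies over $f(B(z,2\varepsilon'))$, because $R^Ce^{-R^{1/6}}<\varepsilon'$. With (1.1), this proves (2.3).

Now move $z_{j-1}$ to a point distributed uniformly in $B(z_{j-1},\varepsilon')$. The next point can lie in $B(z_0,2\delta)$ only if $z_{j-1}\in\mathcal T[R^{1/6},6R]$. So (2.3) and Lemma 2.2 with $\eta=\delta'$ give
$$\mathbf P(\mathcal B_j)\le(\delta')^{1/2}+R^C\delta\le2\delta^{1/2}.$$

Call a point of $Z_2$ *bad* if one of these events occurs for the orbit that starts there. Since $m$ is invariant, the pairs $(\omega,z_0)$ for which one of $z_0,\dots,z_\tau$ is bad have measure at most $R^C\tau^2\delta^{1/2}\le\tau^{-7}$.

Consider an orbit with no bad point. Suppose that $(i,i')$ is a near return, and that all speeds within $C$ of $\|z_i\|$ belong to $Z_2$. Since $\mathcal B_{i'-i}$ fails at $z_i$, there is an $l$ with
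$$i\le l<i'-1,\qquad d(z_l,z_{i'-1})<\delta'.$$
Since $\mathcal A_{i'-1-l}$ fails at $z_l$, there is an $l'$ with
$$l<l'<i'-1,\qquad d(z_{l'},z_l)<\delta.$$
Both $(l,l')$ and $(l',i'-1)$ are near returns, and one of them has less than half the length of $(i,i')$. Their speeds differ from $\|z_i\|$ by at most $C$.

Starting from a near return with an endpoint in $Z_1$, we can repeat this step more than $\log_2\tau$ times. Indeed, the speed changes by at most $C\log\tau$ in all, so it stays well inside $Z_2$. The result is a near return of length less than one, which is impossible. ∎

### §2.4 Proof of Proposition 2.1.

Let $\nu_j$ be the measure on paths with random kicks at the indices $0,\dots,j-1$ only. Thus $\nu_0=\nu$ and $\nu_\tau=\nu'$. Let $\mathcal N$ be the set of sequences that have a near return with an endpoint in $Z_1$.

In a sequence outside $\mathcal N$, each $z_j$ either lies outside $Z_1$, and so is not kicked, or satisfies (2.1) with $\eta=\delta$. Condition on the randomness of the kicks and apply Lemma 2.2. For $A$ disjoint from $\mathcal N$ this gives
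$$|\nu_{j+1}(A)-\nu_j(A)|\le R^C\delta^{1/2}.$$
Summing over $j$ gives $|\nu'(A)-\nu(A)|\le\tau^{-8}$ for all such $A$.

The two measures have the same total mass, so also $\nu'(\mathcal N)\le\nu(\mathcal N)+\tau^{-8}$. Lemma 2.3 gives $\nu(\mathcal N)\le\tau^{-7}$, and the proposition follows. ∎

## Section 3: Unbounded orbits.

### §3.1 A Poincaré inequality.

Let $N$ be the Markov operator of the random kick, acting on real $L^2(m)$. Its kernel is symmetric, and every point stays fixed with probability at least $1/2$. So $N$ is self-adjoint and $0\le N\le1$. The Markov operator of the noisy system is $Qg=N(g\circ f)$. Put
$$\mathcal D(g)=\langle g,g-Qg\rangle .$$

**Proposition 3.1:** *Let $R$ be large. For every $\omega$ and every $g\in L^2(m)$:*

*(a) $\|g\circ f-g\|^2\le4\mathcal D(g)$ and $\langle g,(1-N)g\rangle\le12\,\mathcal D(g)$.*

*(b) If $\bar g$ is the mean of $g$ over $Z_0$, then $\int_{Z_0}|g-\bar g|^2dm\le R^C\mathcal D(g)$.*

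The point of (b) is that the constant is polynomial in $R$, although the kicks are smaller than every power of $R$.

### §3.2 Moving in the stable and unstable directions.

A *word* is a finite product of elements $\exp(bU_i^\pm)$. Every element of $G$ can be written as a word.

For $|t|\le1/2$, take the fields $\hat U_i^+$ of Lemma 1.1 with $s=-1$, and the fields $\hat U_i^-$ with $s=1$. Given a word $q$, follow the flows of these fields in the order, and for the lengths of time, that $q$ prescribes. This defines a map $\hat q_t$ on a slab at time $t$. By Lemma 1.1(a),
$$\hat q_t(p,E)=(pq,E)+O(1/r_0),\tag{3.1}$$
and $\hat q_t$ and its inverse have bounded derivatives. The constants here and in the next lemma depend only on the number and sizes of the letters of $q$.

Put $g_t=g\circ\Phi_{t,0}$, so that $g_{t'}\circ\Phi_{t,t'}=g_t$.

**Lemma 3.2:** *On any slab that meets $Z_0$,*
$$\|g_t\circ\hat q_t-g_t\|^2\le R^C\big(\|g\circ f-g\|^2+\langle g,(1-N)g\rangle\big).$$

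**Proof:** The Jacobians are bounded, so it is enough to treat a single letter. Let $h$ be the flow of $\hat U_i^+$ for a bounded time, and put
$$\kappa=\Phi_{t,-1}\circ h\circ\Phi_{-1,t}.$$
This map and its inverse have bounded Jacobians. By Lemma 1.1(b) it moves points by at most $Ce^{-r_0/2}$. In $TM$ that is less than $\varepsilon/2$.

We have $g_t=(g\circ f)\circ\Phi_{t,-1}$. Therefore, on the appropriate slabs,
$$\|g_t\circ h-g_t\|=\|g\circ f\circ\kappa-g\circ f\|\le C\|g\circ f-g\|+\|g\circ\kappa-g\| .$$
To estimate the last term, put
$$o(z)=k_R\int_{Z_1\cap B(z,\varepsilon)}|g(z)-g(w)|^2dm(w),$$
so that $\int_{Z_1}o\,dm=2\langle g,(1-N)g\rangle$.

Compare both $g(z)$ and $g(\kappa z)$ with $g(w)$, and average over $w\in B(z,\varepsilon/2)$. By (1.1),
$$|g(\kappa z)-g(z)|^2\le R^C\big(o(z)+o(\kappa z)\big).$$
Integration completes the proof for $\hat U_i^+$. For $\hat U_i^-$, use $g_t=(g\circ f^{-1})\circ\Phi_{t,1}$ in the same way. ∎

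### §3.3 Proof of Proposition 3.1.

Put $g'=g\circ f$. Since $\|g'\|=\|g\|$,
$$2\mathcal D(g)=\|g-Ng'\|^2+\|g'\|^2-\|Ng'\|^2 .$$
Since $0\le N\le1$,
$$\|g'\|^2-\|Ng'\|^2\ge\langle g',(1-N)g'\rangle\ge\|g'-Ng'\|^2 .$$
Both parts of (a) now follow from the triangle inequality.

For (b), we construct a family of maps that almost preserve $g$ and that can move a point in every direction, including that of $E$. Fix $p_0\in F$, and choose the following words.

- Words $q^1,q^2$ such that the first vector of the frame $p_0q^i$ is tangent to $\Gamma_i$.
- A word $\iota$ representing the rotation $(e_0,e_1)\mapsto(-e_0,-e_1)$. It fixes base points, and $\iota\exp(aX)\iota^{-1}=\exp(-aX)$.
- A family of words $\pi(b)$, with $b\in[-2b_0,2b_0]^{\dim F}$, such that $\pi(0)=1$ and $b\mapsto p\pi(b)$ is an embedding for every $p\in F$.

To obtain $\pi(b)$, note that by Sard's theorem some product of letters has full rank at some point, as a function of the sizes of its letters. Freeze all but $\dim F$ of these sizes, multiply by the inverse of the value at that point, and take $b_0$ small.

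Consider a slab of speed $r_0$ at time $0$ that meets $Z_0$. Let $|a|\le A$ and $|b_i|\le b_0$, where $A$ will be chosen below, and put $t=a/r_0$. Define $h_{a,b}$ by applying the following maps from left to right:
$$\hat q^1_0,\quad\Phi_{0,t},\quad\hat\iota_t,\quad\Phi_{t,2t},\quad\widehat{(\iota^{-1}(q^1)^{-1}q^2)}_{2t},\quad\Phi_{2t,t},\quad\hat\iota_t,\quad\Phi_{t,0},\quad\widehat{(\iota^{-1}(q^2)^{-1}\pi(b))}_0 .$$
Informally, the point runs out and back along $\Gamma_1$ in forward time. It then runs out and back along $\Gamma_2$ in backward time, and arrives at time $0$ again.

Write $h_{a,b}(p,E)=(p',E')$, and let $r_0\to\infty$ with $A$ fixed. By (1.3) and (3.1), the action of each factor on $F$ converges uniformly to a right multiplication. The relation $\iota\exp(aX)\iota^{-1}=\exp(-aX)$ shows that the product of these multiplications is $\pi(b)$. Thus
$$p'=p\pi(b'),\qquad b'=b+o(1).\tag{3.2}$$

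Next we compute $E'$. Each word changes the energy by $O(1/r_0)$, with a constant independent of $A$. The four evolution maps change it by the integral of $\partial_tV$, and during them $\partial_tV=u+O(A/r_0)$.

Let $p$ lie in a small neighborhood $\mathcal O$ of $p_0$, depending on $A$, and let $r_0$ be large. Then the four arcs stay within $1/A$ of the corresponding arcs of $\Gamma_1$ and $\Gamma_2$. The integral of $u$ along $\Gamma_i$ from $0$ to $a$ is $a\bar u_i+O(1)$. Hence
$$r_0(E'-E)=2a(\bar u_1-\bar u_2)+O(1),\tag{3.3}$$
with an error bound independent of $A$.

By Hypothesis 1.0, we can fix $A$ so that the two sides of (3.3) have modulus greater than $1$ at $a=\pm A$, with opposite signs at the two ends. Apply the Poincaré–Miranda theorem, the intermediate value theorem for a box, to (3.2) and (3.3). It shows that $(a,b)\mapsto h_{a,b}(p,E)$ attains every point $(p\pi(b'),E')$ with $|b_i'|\le b_0/2$ and $|E'-E|\le1/r_0$.

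Shrink $\mathcal O$ if necessary, and let $J$ be an energy interval of length $1/r_0$ in the slab. Then every point of the *box* $\mathcal O\times J$ is attained from every point of that box.

By (1.3) and Lemma 1.1(a), the maps $h_{a,b}$ are uniformly Lipschitz in $(a,b)$. The parameter space has the same dimension as $F\times\mathbb R$. So the area formula gives
$$\iint_{(\mathcal O\times J)^2}|g(z)-g(z')|^2\,dm(z)\,dm(z')\le R^C\int\|g\circ h_{a,b}-g\|^2_{L^2(\mathcal O\times J)}\,da\,db .$$
The evolution maps preserve the family $g_t$ exactly, and all factors of $h_{a,b}$ have bounded Jacobians and inverse Jacobians. By Lemma 3.2 and part (a), the right side is at most $R^C\mathcal D(g)$.

Cover $F$ by finitely many of the sets $\mathcal O$. Cover the energies of $Z_0$ by intervals $J$, with consecutive intervals overlapping in about half their length. This gives at most $R^C$ boxes that cover $Z_0$. Since $F$ is connected, any two boxes are joined by a chain of boxes in which consecutive overlaps have measure at least $R^{-C}$.

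On each box, $g$ is within $R^C\mathcal D(g)^{1/2}$ of its mean in $L^2$. Comparing these means along the chains proves (b). ∎

### §3.4 Proof of Theorem A.

Put
$$R_k=2^{2^k},\qquad T_k=e^{(\log R_k)^2},$$
so that $R_{k+1}=R_k^2$ and $T_{k+1}=T_k^4$. Let
$$Y_k=\{z\in\mathcal T[R_{k-1},R_k]:\ \|f^jz\|\le R_k\ \text{ for }0\le j\le T_k\}.$$
These are the points that fail to climb to the next level in time $T_k$.

We first estimate the corresponding quantity for the noisy system with $R=R_k$. Put $D=\mathcal T[0,R]$, and let $g_j(z)$ be the probability that the noisy path starting at $z$ has $z_0,\dots,z_j\in D$. Then $g_0=1_D$ and $g_{j+1}=1_DQg_j\le g_j$. So for some $j\le T_k$,
$$\mathcal D(g_j)=\langle g_j,g_j-g_{j+1}\rangle\le\int(g_j-g_{j+1})\,dm\le m(D)/T_k .$$
The function $g_j$ vanishes on $Z_0\setminus D$, which is at least half of $Z_0$. By Proposition 3.1(b) and the Cauchy–Schwarz inequality,
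$$\int_{Z_0}g_{\lfloor T_k\rfloor}\,dm\le\int_{Z_0}g_j\,dm\le R^CT_k^{-1/2}.$$

Since $T_k\le\tau$, Proposition 2.1 transfers this estimate to true orbits:
$$\int m(Y_k)\,d\mathbf P\le R_k^CT_k^{-1/2}+\tau^{-6}\le R_k^CT_{k-1}^{-2}.$$
By Markov's inequality and the Borel–Cantelli lemma, almost every $\omega$ satisfies
$$m(Y_k)\le T_{k-1}^{-3/2}\quad\text{for all large }k .$$

Let $t_k(z)\in[0,\infty]$ be the first $j\ge0$ with $\|f^jz\|>R_k$, and define
$$S=\{z:\ \limsup_{k\to\infty}t_k(z)/T_k\le2\}.\tag{3.4}$$
All forward orbits in $S$ are unbounded. The set $S$ is invariant, because $t_k(fz)=t_k(z)-1$ once $R_k\ge\|z\|$.

Suppose that $\|z\|\ge R_{k-1}$, that $z\notin Y_k$, and that $f^jz\notin Y_{l+1}$ whenever $l\ge k$ and $0\le j\le2T_l$. Then $t_k\le T_k$. By induction,
$$t_{l+1}\le t_l+T_{l+1}\le2T_{l+1}\quad\text{for all }l\ge k,$$
so $z\in S$. Since $m$ is invariant, for large $k$ we obtain
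$$m\big(\{\|z\|\ge R_{k-1}\}\setminus S\big)\le T_{k-1}^{-3/2}+\sum_{l\ge k}3T_l\,T_l^{-3/2}\le2T_{k-1}^{-3/2}.$$
If $R_{k-1}\le R\le R_k$, then $T_{k-1}\ge\exp(\frac14(\log R)^2)$. The theorem follows. ∎

## Section 4: Ergodicity on surfaces.

In this section $n=2$. Fix a set $K=\mathcal T[0,\ell]$ with $\ell\in\mathbb N$, and allow constants to depend on $\ell$.

### §4.1 Return times.

We use Ratner's estimate [Ra] for the horocycle flow $\psi_a$ generated by $U_1^+$. There is a $\gamma>0$ such that every smooth $w$ of mean zero on $F$ satisfies
$$\Big|\int (w\circ\psi_a)\,w\,d\mu\Big|\le C\|w\|_{C^4}^2|a|^{-\gamma}.\tag{4.1}$$
Below, $\gamma$ denotes a positive constant that may decrease from line to line.

**Lemma 4.1:** *For every $\omega$ and every integer $T\ge1$,*
$$m\{z\in K:\ f^jz\notin K\text{ for }1\le j\le T\}\le CT^{-\gamma}.$$

**Proof:** Let $w_t$ be $\partial_tV(\cdot,t)$ minus its mean over $M$. The means integrate to zero over a period. So the change of energy in one period is
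$$\Delta=\int_0^1w_t(x(t))\,dt .$$
A slab has bounded measure, because $n=2$. Let $\xi\ge0$ be a fixed smooth bump function equal to $1$ on $[-1,1]$, and let $E_0=r_0^2/2$. We claim that
$$\int\xi(E-E_0)\,\Delta^2\,dm\le Cr_0^{-\gamma}.\tag{4.2}$$

Expand $\Delta^2$ as an integral over pairs of times $s<t$. Pairs with $t-s<r_0^{-1/2}$ contribute $O(r_0^{-1/2})$. For any other pair, the contribution is $\int\Xi\,w_t\,dm$, computed at time $t$, where
$$\Xi=\big(\xi(E-E_0)\circ\Phi_{t,0}\big)\,\big(w_s\circ\Phi_{t,s}\big).$$
Let $\hat U$ be the field $\hat U_1^+$ of Lemma 1.1 for the time interval $[0,t]$. Then $|\hat U\Xi|\le Ce^{-\sqrt{r_0}}$.

Put $A=r_0^{1/4}$, and write $w_t=w^A+U_1^+b$, where
$$w^A=\frac1A\int_0^Aw_t\circ\psi_a\,da,\qquad b=-\int_0^A\Big(1-\frac aA\Big)w_t\circ\psi_a\,da .$$
By (4.1), $\|w^A\|_{L^2(\mu)}\le CA^{-\gamma}$. Since $\|D\psi_a\|\le C(1+a^2)$, we have $\|b\|_{C^1}\le CA^3$. Lemma 1.1(a),(c) and an integration by parts give
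$$\int\Xi\,U_1^+b\,dm=-\int b\,\big(\hat U\Xi+\Xi\operatorname{div}\hat U\big)\,dm+O(A^3/r_0)=O(A^3/r_0).$$
This proves (4.2).

Now let $H$ be large. Let $\Theta$ be the function of the energy at time $0$ that equals $1$ for $E\le H$, equals $0$ for $E\ge2H$, and is linear in between. Apply (4.2) and the Cauchy–Schwarz inequality on $O(H)$ slabs. This gives
$$\int|\Theta\circ f-\Theta|\,dm\le CH^{-\gamma}.$$

Let $K_j$ be the set of $z\in K$ with $f^iz\notin K$ for $1\le i\le j$. The sets $f^jK_j$, $j\ge0$, are pairwise disjoint. So the points of $K_T$ that stay in $\{E\le2H\}$ up to time $T$ have measure at most $CH/T$.

Every other point of $K_T$ satisfies $\sum_{j<T}|\Theta(f^{j+1}z)-\Theta(f^jz)|\ge1$. By the same disjointness, these points have measure at most $\int|\Theta\circ f-\Theta|\,dm$. Take $H=T^{1/2}$ to finish the proof. ∎

### §4.2 Proof of Theorem B.

By Lemma 4.1, almost every point of $K$ returns to $K$. The first return map $f_K$ preserves the finite measure $m|_K$. Since $\ell$ is arbitrary, $f$ is conservative.

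Let $\varphi$ be a continuous function on $K$ with $|\varphi|\le1$, extended by zero. Let $\varphi^*(\omega,z)$ be its Birkhoff average under $f_K$. We show that, for almost every $\omega$, this average is constant almost everywhere on $K\cap S$, where $S$ is defined by (3.4).

Take $R=R_k$, and put
$$\beta=e^{-(\log R)^{5/2}},\qquad \lambda=\tau^{-1/2}.$$
For a sequence $\mathbf z=(z_j)_{j\ge0}$, define
$$\Sigma(\mathbf z)=\sum_{j\ge0}\beta\varphi(z_j)\prod_{i=0}^j\big(1+\lambda+\beta1_K(z_i)\big)^{-1}.$$
A telescoping sum shows that $|\Sigma|\le1$, and that the terms with $j>\tau$ contribute at most $(1+\lambda)^{-\tau}$. This last quantity tends to $0$ as $k\to\infty$.

Let $g^0_k(\omega,z)$ be the value of $\Sigma$ on the true orbit of $z$. Let $g_k(\omega,z)$ be its expected value on the noisy path starting at $z$. We find the limit of each function, and then compare the two limits.

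*The true orbits.* Let $0=n_0<n_1<\cdots$ be the times at which the orbit of $z\in K$ visits $K$, and put $\beta'=\beta/(1+\lambda)$. Then
$$g_k^0=\sum_{i\ge0}\beta'(1+\beta')^{-i-1}(1+\lambda)^{-n_i}\varphi(f_K^iz).$$
The terms with $i>\beta^{-2}$ contribute $o(1)$. By Lemma 4.1 and the invariance of $m|_K$, we have $n_i\le\tau^{1/4}$ for all $i\le\beta^{-2}$, outside a set of measure at most
$$C\beta^{-2}(\beta^2\tau^{1/4})^{-\gamma}=o(1).$$
Outside that set the factors $(1+\lambda)^{-n_i}$ with $i\le\beta^{-2}$ tend to $1$ uniformly. What remains is an Abel mean for $f_K$. So the ergodic theorem and bounded convergence give
$$g_k^0\to\varphi^*\quad\text{in }L^1(\Omega\times K).\tag{4.3}$$

*The noisy paths.* The function $g_k$ belongs to $L^2(m)$, since $\|Q\|\le1$ and $\lambda>0$. By the Markov property,
$$(1+\lambda+\beta1_K)g_k=\beta\varphi+Qg_k .$$
Taking the inner product with $g_k$ gives $\mathcal D(g_k)\le\beta\,m(K)$. Let $\bar g_k(\omega)\in[-1,1]$ be the mean of $g_k$ over $Z_0$.

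If $z\in K$ and $t_k(z)\le3T_k$, then $f^{t_k(z)}z\in Z_0$. Hence
$$|g_k(z)-\bar g_k|\le\sum_{0\le j\le3T_k}\Big(|g_k\circ f-g_k|+|g_k-\bar g_k|\,1_{Z_0}\Big)(f^jz).$$
By Proposition 3.1, the $L^2(m)$ norm of the right side is at most $R^CT_k\beta^{1/2}$, which tends to $0$. Every $z\in S$ satisfies $t_k(z)\le3T_k$ for all large $k$. Therefore
$$(g_k-\bar g_k)1_S\to0\quad\text{in }L^1(\Omega\times K).\tag{4.4}$$

*Comparison.* Let $\Xi(\omega,z)$ be a bounded function on $\Omega\times K$ that depends on only finitely many coefficients of $\omega$. For large $k$, these are among the coefficients held fixed in Section 2. Apply Proposition 2.1 to $\Sigma$ truncated at $j=\tau$. We obtain
$$\iint\Xi\,(g_k-g_k^0)\,dm\,d\mathbf P\to0.\tag{4.5}$$
Such functions $\Xi$ are dense in $L^1(\Omega\times K)$, and $|g_k-g_k^0|\le2$. So (4.5) holds for every integrable $\Xi$.

Pass to a subsequence along which $\bar g_k$ converges weak-$*$ in $L^\infty(\Omega)$, and call the limit $\bar g$. Combining (4.3), (4.4) and (4.5), we find that
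$$\iint\Xi\,1_S\,\big(\varphi^*-\bar g(\omega)\big)\,dm\,d\mathbf P=0$$
for every integrable $\Xi$. Thus, for almost every $\omega$, we have $\varphi^*=\bar g(\omega)$ almost everywhere on $K\cap S$.

Apply this to a countable dense set of functions $\varphi$ and to every $\ell$. For almost every $\omega$, each map $f_K$ is then ergodic on $K\cap S$. An $f$-invariant subset of $S$ therefore meets each $K\cap S$ in a set of zero or full measure. Since the sets $K$ increase to $TM$, the map $f|_S$ is ergodic.

Finally, conservativity gives $\liminf\|v(t)\|<\infty$ almost everywhere, and (3.4) gives $\limsup\|v(t)\|=\infty$ on $S$. ∎

**Remarks:**

Ergodicity is proved only for surfaces. The dimension enters through Lemma 4.1, where the bounded measure of a slab forces recurrence. We make no claim about Lyapunov exponents on $S$.

The method needs infinitely many parameters, because each range of speeds uses a finer scale of the potential. It does not decide whether the theorems hold for every potential satisfying Hypothesis 1.0, for a Baire generic potential, or for a typical analytic one.

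Constant curvature is used in Lemma 1.1, where the equality of the expansion and contraction rates gives the $C^1$ bound. It is also used in §3.3, through the action of $G$, and in (4.1). Lemma 2.2 holds on any closed manifold.
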